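\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HD}{\mathcal{H}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mh}{\widehat{\mathcal{M}}}
\newcommand{\als}{\boldsymbol{\alpha}}
\newcommand{\bes}{\boldsymbol{\beta}}
\newcommand{\ab}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
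\newcommand{\one}{\mathbf{1}}
\newcommand{\de}{\partial}
\newcommand{\dsw}{\partial^{\mathrm{sw}}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\SFC}{\mathit{SFC}}
\newcommand{\SFH}{\mathit{SFH}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title[A local formula for the Heegaard Floer differential]{Circular backbones and a local formula for the Heegaard Floer differential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We associate to an arbitrary Heegaard diagram a chain complex of integer height functions, whose differential changes the height of one region or one crossing at a time. For rational homology spheres, for knots in them, and for all balanced sutured manifolds with $H_2=0$, this complex computes the hat version of Heegaard Floer homology over $\Z$. Cancelling its acyclic part gives a closed formula for a differential on the generators of the diagram itself, which agrees with the holomorphic differential up to a triangular change of basis. We also obtain a formula for the number of holomorphic discs in every indecomposable domain of every sutured Heegaard diagram.
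\end{abstract}
\maketitle

\section{Introduction}

Heegaard Floer homology \cite{OS04a} is an invariant of $3$-manifolds, computed by a chain complex built from a Heegaard diagram. Knot Floer homology \cite{OS04b,Ras} and Juh\'asz's sutured Floer homology \cite{Juh} are built in the same way, and the sutured theory contains the hat versions of the other two. Much of the complex is visible in the diagram: the generators, the domains joining them, and the Maslov index of each domain. The differential is not. It counts holomorphic discs, and this count is known only for a few shapes of domain. In general it even depends on the almost complex structure.

The known combinatorial descriptions avoid the difficulty by using special presentations. These include grid diagrams \cite{MOS,MOST}, nice diagrams \cite{SW}, factorizations into arc-slides \cite{LOTFactor}, and knot projections resolved or cut into elementary pieces \cite{BL,OS18,OS19}. They leave open the problem of writing down the differential on a Heegaard diagram that is given in advance. An early instance is the diagram of a knot projection from \cite{OS03}, whose generators are the Kauffman states of the projection.

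We approach the problem through a larger complex. Let $\HD$ be a sutured Heegaard diagram and let $\x_0$ be a generator. We replace each attaching circle by an arc that spirals $2n$ times around it and then runs out to the boundary of the surface. The two families of arcs cross each other and cut the surface into regions. A \emph{height function} assigns an integer to each region and each crossing, subject to one constraint at each corner. The height functions span a complex $\C(\HD,\x_0,n)$, whose differential either raises one disc region by one or lowers one crossing by one, with the usual Koszul signs. See Definitions~\ref{def:complex} and~\ref{def:unrolled}.

\begin{theorem}\label{thm:IntroHomology}
Let $\HD$ be any diagram for a balanced sutured manifold $(M,\gamma)$ with $H_2(M)=0$, and let $\mathfrak s$ be the $\Spin^c$ structure of a generator $\x_0$. For all sufficiently large $n$, there is an isomorphism of relatively graded abelian groups
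\[
H_*(\C(\HD,\x_0,n))\cong \SFH(M,\gamma,\mathfrak s;\Z).
\]
\end{theorem}

The hypothesis holds for $\widehat{\mathit{HF}}$ of a rational homology sphere and for $\widehat{\mathit{HFK}}$ of a knot in one.

Most height functions cancel in pairs, and the survivors correspond to generators of $\HD$. The induced differential is a signed count of \emph{sweeps}, which are certain orders in which the regions of a domain can be raised one at a time (Definition~\ref{def:sweep}). We can compare this count with the holomorphic one on any diagram. Let $\Pc_m$ be the set of domains that start at $\x_0$ and have all multiplicities between $-m$ and $m$. It is the basis of a finite subquotient $(\CF_m,\de)$ of the Floer complex with totally twisted coefficients. When $H_2(M)=0$ and $m$ is large, this is the whole Floer complex in the $\Spin^c$ structure of $\x_0$.

\begin{theorem}\label{thm:IntroChain}
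Let $\HD$ be any balanced sutured Heegaard diagram, let $\x_0$ be a generator, and let $n\geq 2m+2$. The signed counts of sweeps define a differential $\dsw$ on $\CF_m$, and there is a grading-preserving isomorphism of complexes $\Phi\colon(\CF_m,\dsw)\to(\CF_m,\de)$ of the form
\[
\Phi(D)=\pm D+\sum_{E>D}c_{D,E}\,E .
\]
\end{theorem}

A change of almost complex structure alters $\de$ by a change of basis of this same form, so some such ambiguity is to be expected. It disappears for a nonzero positive domain that is \emph{indecomposable}, meaning that it is not a concatenation of two nonzero positive domains.

\begin{corollary}\label{cor:IntroCount}
For an indecomposable domain $D$ of index one in any balanced sutured Heegaard diagram, $\#\Mh(D)$ equals the signed number of sweeps of $D$, up to an overall sign.
\end{corollary}

\begin{corollary}\label{cor:IntroKauffman}
For any projection of a knot $K\subset S^3$, the sweep counts define a differential on the free abelian group of Kauffman states. The resulting complex is isomorphic to $\widehat{\CF}(S^3;\Z)$ for the diagram of \cite{OS03}, by an isomorphism preserving the Alexander filtration of $K$.
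\end{corollary}

The results have two limits. We treat only the hat version. Also, when $H_2(M)\neq0$, Theorem~\ref{thm:IntroChain} determines each finite piece of the twisted complex but not the action of $H_2(M)$, so we do not obtain a formula for the untwisted homology in that case.

\subsection*{Context and motivation}

Our strategy resembles that of Manion--Marengon--Willis \cite{MMW}, who compare Ozsv\'ath--Szab\'o's algebras with larger strands algebras. They accommodate circular backbones by recording how many times a strand winds. The differential of their larger model is a sum of commuting local terms. They recover the smaller model by splitting the larger one into a tensor product of local complexes. These three steps have analogues on a Heegaard diagram, with the attaching circles as the circular backbones. Our proofs do not use any theorem of \cite{MMW}.

Several other ingredients are borrowed. The triangle argument in Section~\ref{sec:unroll} is the one used for large surgeries in \cite{OS04b,Ras}. Li--Ye \cite{LY} use a related passage to heavily twisted sutures in instanton theory. Our states and moves generalize Kauffman's states and clock moves \cite{Kau}, and the lattice structure on height functions is due to Propp \cite{Pro}. For a square grid, our states are the domino tilings of an Aztec diamond, and the cancellation in Section~\ref{sec:split} lifts an identity between determinants and sums over alternating sign matrices \cite{RR,EKLP}. Related state models appear in \cite{CDR} for the Alexander polynomial and in \cite{JKR} for the sutured manifolds of plane bipartite graphs.

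The closest earlier result is that of Sarkar--Wang \cite{SW}. They modify a diagram by an inductive procedure until the differential counts bigons and rectangles. This gives an algorithm modulo $2$, but not a formula on the original diagram. Ozsv\'ath--Stipsicz--Szab\'o \cite{OSS} construct signs for nice diagrams combinatorially, and for grid diagrams such signs are compared with analytic ones in \cite{Eft}. Our signs are identified with the analytic ones as part of the proof; see Remark~\ref{rem:nice} for the nice case. We make no claim that the formula is an efficient way to compute.

\subsection*{Organization}

Section~\ref{sec:background} collects the facts we need about sutured Floer complexes. In Section~\ref{sec:complex} we define the complex of height functions for two families of arcs, and in Section~\ref{sec:split} we cancel its acyclic part. Section~\ref{sec:qi} identifies it with a Floer complex. In Section~\ref{sec:unroll} we pass from circles to arcs and prove the results above.

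\section{Background on sutured Floer complexes}\label{sec:background}

\subsection{Diagrams and domains}

By a \emph{diagram} we mean a balanced sutured Heegaard diagram $\HD=(\Sigma,\als,\bes)$ as in \cite{Juh}. Thus $\Sigma$ is a compact oriented surface, and $\als$ and $\bes$ are transverse families of $g$ disjoint circles each. Every component of $\Sigma\setminus\als$ and of $\Sigma\setminus\bes$ meets $\de\Sigma$. A pointed diagram on a closed surface becomes such a diagram when a disc around each basepoint is deleted.

A \emph{crossing} is a point of $\als\cap\bes$, and a \emph{generator} is a set of crossings with one on each circle. A \emph{region} is a component of $\Sigma\setminus(\als\cup\bes)$. It is \emph{outer} if it meets $\de\Sigma$, and \emph{inner} otherwise. A \emph{corner} $q$ is one of the four quadrants at a crossing $v_q$, and it lies in a region $F_q$. We call $q$ \emph{initial}, and set $\varepsilon(q)=1$, if the oriented boundary of $F_q$ leaves $q$ along $\als$. Otherwise $q$ is \emph{terminal} and $\varepsilon(q)=-1$. The two types alternate around each crossing and around each region.

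A \emph{domain} from $\x$ to $\y$ is an integer-valued function $D$ on the regions, zero on the outer ones, such that
\begin{equation}\label{eq:domain}
\sum_{q\text{ at }v}\varepsilon(q)D(F_q)=\one_{\x}(v)-\one_{\y}(v)
\end{equation}
at every crossing $v$. Equivalently, $\de D$ runs from $\x$ to $\y$ along $\als$ and returns along $\bes$. A domain is determined by its boundary. The periodic domains form a group isomorphic to $H_2(M)$. We call $D$ \emph{positive} if $D\geq0$.

We use the cylindrical formulation of \cite{Lip}. The index of a domain is
\begin{equation}\label{eq:index}
\mu(D)=e(D)+n_{\x}(D)+n_{\y}(D),
\end{equation}
where $e$ is the Euler measure and $n_{\x}$ is the sum of the average multiplicities at the points of $\x$. Only positive domains have holomorphic representatives. If $D$ is an embedded disc with convex corners that contains no other point of $\x$, then $\#\Mh(D)=\pm1$; see \cite[Section 9]{Ras}.

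\begin{definition}\label{def:CFm}
Fix a generator $\x_0$ and a finite set $\z$ of marked points off the circles. Let $\Pc_m$ be the set of domains $D$ starting at $\x_0$ with $|n_z(D)|\leq m$ for all $z\in\z$. When this set is finite, let $\CF_m(\HD)$ be the free abelian group on it, with
\[
\de D=\sum_{E\in\Pc_m,\ \mu(E-D)=1}\#\Mh(E-D)\,E .
\]
Unless we say otherwise, $\z$ meets every region.
\end{definition}

A domain from $\x_0$ lying between two elements of $\Pc_m$ is again in $\Pc_m$, so $\de^2=0$. No admissibility condition is needed, since only finitely many domains occur. The signs come from a coherent orientation \cite{OS04a,AM}; another choice only changes the signs of basis elements. If $H_2(M)=0$, a domain from $\x_0$ is determined by its endpoint. In that case $\CF_m(\HD)$ is, for large $m$, the summand of the sutured complex $\SFC(\HD)$ containing $\x_0$.

\subsection{Marked points and Heegaard moves}

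Suppose now that $\HD$ has no nonzero periodic domains. Put
\[
A=H_1(\Sigma\setminus\z)/\langle\als,\bes\rangle ,
\]
and let $\ell_z\in A$ be the class of a small loop around $z\in\z$. The $\ell_z$ are linearly independent, because a relation among them gives a periodic domain. For generators $\x$ and $\y$, let $\epsilon(\x,\y)\in A$ be the class of a cycle running from $\x$ to $\y$ along $\als$ and back along $\bes$. We have $\epsilon(\x,\y)=\sum k_z\ell_z$ exactly when there is a domain from $\x$ to $\y$ with multiplicities $k_z$ at the marked points.

Give the generators degrees $\sigma(\x)$ in an $A$-torsor, with $\sigma(\y)-\sigma(\x)=\epsilon(\x,\y)$. Order the torsor by declaring the $\ell_z$ positive. Then $\SFC(\HD)$ is filtered: the differential does not decrease $\sigma$.

\begin{theorem}\label{thm:invariance}
Suppose that two marked diagrams without nonzero periodic domains are related by isotopies, handleslides, and (de)stabilizations supported away from $\z$. Then their complexes over $\Z$ are filtered homotopy equivalent, with respect to an isomorphism of $A$-torsors, and the equivalence preserves relative Maslov gradings.
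\end{theorem}

This is the invariance theorem of \cite{Juh}, with marked points tracked as in the construction of the knot filtration \cite{OS04b}. See \cite{AE} for a general treatment with many marked points. We apply it through a single operation.

\begin{definition}\label{def:cancel}
Let $\alpha\in\als$ and $\beta\in\bes$ meet in exactly one point. Cutting $\Sigma$ along $\alpha\cup\beta$ creates a boundary circle made of two copies of $\alpha$ and two copies of $\beta$. Glue a square $Q$ to this circle. Reconnect each circle that crossed $\alpha$ or $\beta$ by a straight segment across $Q$, and discard $\alpha$ and $\beta$. We say that the new diagram is obtained by \emph{cancelling} the pair $(\alpha,\beta)$.

Cancellation also acts on generators. If $\x$ contains the point $\alpha\cap\beta$, delete it. Otherwise, replace the points $p\in\alpha$ and $p'\in\beta$ of $\x$ by the point of $Q$ where the segments through $p$ and $p'$ cross.
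\end{definition}

\begin{lemma}\label{lem:cancel}
Cancellation is a composition of handleslides, isotopies, and a destabilization, all supported near $\alpha\cup\beta$. Its action on generators preserves the classes $\epsilon(\x,\y)$.
\end{lemma}

\begin{proof}
Slide the other $\beta$-circles over $\beta$, along $\alpha$, until they miss $\alpha$. Then slide the other $\alpha$-circles over $\alpha$, along $\beta$, until they miss $\beta$. A neighborhood of $\alpha\cup\beta$ is now a punctured torus disjoint from the other circles, and we replace it by a disc. The strands we slid run around this disc, and an isotopy across it makes them straight.

For the second claim, collapse $\alpha\cup\beta$ to a point in the old surface and $Q$ to a point in the new one. Neither collapse changes $A$. The two quotient spaces are the same, and the connecting cycles can be chosen to have the same image.
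\end{proof}

\section{The complex of height functions}\label{sec:complex}

\subsection{Arc pairs and states}

\begin{definition}
An \emph{arc pair} $\Zc=(\Sigma,\ab,\bb)$ consists of a compact oriented surface without closed components and two transverse families of $g$ disjoint properly embedded arcs each. We require all endpoints to be distinct. Crossings, generators, regions, and corners are defined as before, with $\ab$ in the role of $\als$. We also require that a generator exist.

The crossings cut each arc into two \emph{ends}, which reach $\de\Sigma$, and some number of \emph{edges}. Each corner has two \emph{sides}, one in $\ab$ and one in $\bb$.
\end{definition}

A region adjacent to an end is outer, and every inner region has corners.

\begin{definition}
The \emph{closure} $\bar\Zc=(\bar\Sigma,\bar\ab,\bar\bb)$ is the diagram obtained by attaching one band to $\Sigma$ at the two endpoints of each arc, and closing up the arc along the core of that band.
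\end{definition}

The closure has the same generators and inner regions as $\Zc$. Both sides of each core lie in outer regions, so the boundary of a domain never runs over a band. In particular, $\bar\Zc$ has no nonzero periodic domains.

\begin{definition}
A \emph{state} of $\Zc$ is a set $s$ of corners such that each edge is a side of exactly one corner in $s$, and no end is a side of a corner in $s$.
\end{definition}

Visually, a state matches the edges of $\ab$ with the edges of $\bb$, joining each edge to a neighbor around one corner.

\subsection{Height functions}

We refer to regions and crossings together as \emph{cells}.

\begin{definition}
A \emph{height function} from a state $s$ to a state $t$ is an integer-valued function $h$ on the cells, zero on the outer regions, such that for every corner $q$,
\begin{equation}\label{eq:height}
\one_t(q)=\one_s(q)+\varepsilon(q)\bigl(h(F_q)-h(v_q)\bigr).
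\end{equation}
Let $L(s)$ be the set of height functions starting at $s$.
\end{definition}

\begin{lemma}\label{lem:heights}
\begin{enumerate}
\item There is at most one height function from $s$ to $t$. In particular, $L(s)$ is finite.
\item A function $h$ that is zero on the outer regions lies in $L(s)$ if and only if the right side of \eqref{eq:height} is $0$ or $1$ at every corner. Such a function vanishes at every crossing adjacent to an end.
\item The set $L(s)$ is closed under pointwise maximum.
\end{enumerate}
\end{lemma}

\begin{proof}
The difference of two height functions from $s$ to $t$ satisfies $h(F_q)=h(v_q)$ at every corner. It is therefore constant on the crossings of each arc. It vanishes at the first crossing of the arc, which touches an outer region. Hence it vanishes on all crossings and then on all regions. This proves (1).

For (2), define $t$ by \eqref{eq:height}. An edge is a side of four corners. In the sum of $\varepsilon(q)(h(F_q)-h(v_q))$ over these corners, each adjacent region and each endpoint appears twice with opposite signs. Thus $t$ uses the edge exactly once, as $s$ does. An end is a side of two corners at a crossing $v$, and there the right side of \eqref{eq:height} takes the values $h(v)$ and $-h(v)$. Both must be zero, so $t$ is a state.

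By (2), $L(s)$ is defined by inequalities of the form $k\leq h(F)-h(v)\leq k+1$. These are preserved by taking maxima, which proves (3).
\end{proof}

Being joined by a height function is an equivalence relation on states. We identify $L(s)$ with the equivalence class of $s$.

\subsection{The differential}

Fix a total order on the cells. A cell is \emph{active} if it is a crossing or an inner region homeomorphic to a disc. Let $\delta_c$ be the indicator function of $c$ when $c$ is a region, and minus the indicator function when $c$ is a crossing.

\begin{definition}\label{def:complex}
Let $\C(\Zc,s)$ be the free abelian group on $L(s)$, with
\[
\de h=\sum_{\substack{c\text{ active}\\ h+\delta_c\in L(s)}}(-1)^{\sum_{c'<c}h(c')}\,(h+\delta_c),
\qquad
\gr(h)=\sum_v h(v)-\sum_F\chi(F)h(F).
\]
We call the passage from $h$ to $h+\delta_c$ a \emph{flip} of $c$. Let $\C(\Zc)$ be the direct sum of these groups over one state $s$ from each equivalence class.
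\end{definition}

In terms of states, a cell can be flipped when all its terminal corners are occupied. The flip replaces them by its initial corners, and lowers $\gr$ by one.

\begin{lemma}\label{lem:dsquared}
We have $\de^2=0$.
\end{lemma}

\begin{proof}
Suppose that $h$ and $h+\delta_c+\delta_{c'}$ both lie in $L(s)$. Adding $\delta_c$ increases $h(F_q)-h(v_q)$ by one at each corner $q$ of $c$, and this difference is allowed only two values. Thus $c$ and $c'$ are distinct and share no corner. Each constraint then involves at most one of them, so both $h+\delta_c$ and $h+\delta_{c'}$ lie in $L(s)$. The two resulting terms of $\de^2h$ have opposite signs.
\end{proof}

Consider the graph with vertex set $L(s)$ and an edge for each flip. A \emph{square} is a subgraph with vertices $h$, $h+\delta_c$, $h+\delta_{c'}$, $h+\delta_c+\delta_{c'}$.

\begin{lemma}\label{lem:signs}
Any two assignments of signs to the flips for which all squares anticommute differ by changing the signs of basis elements.
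\end{lemma}

\begin{proof}
The ratio of the two assignments has product $1$ around every square. We must show that it has product $1$ around every closed path.

Remove any backtracks from the path. If something remains, choose a vertex $h$ on it minimizing $\sum_ch(c)$. Its two neighbors are obtained from $h$ by increasing two different coordinates. Their maximum lies in $L(s)$ by Lemma~\ref{lem:heights}, and it completes a square. Replacing $h$ by this maximum does not change the product. Each such step increases the sum of all heights along the path, and each removal of a backtrack shortens the path. Since $L(s)$ is finite, the process ends with a constant path.
\end{proof}

\section{A splitting theorem}\label{sec:split}

Given a state, orient each edge toward the corner that uses it, and orient each end toward $\de\Sigma$. A crossing carries zero, one, or two corners of the state. In the first case we call it a \emph{source}, and in the last case a \emph{sink}. The two corners at a sink are opposite. The sink is \emph{upper} if they are terminal, and \emph{lower} if they are initial. Flipping a crossing turns an upper sink into a lower one.

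\begin{lemma}\label{lem:sinkfree}
The sources of a state without sinks form a generator. Every generator $\x$ arises in this way from a unique state $s_{\x}$.
\end{lemma}

\begin{proof}
Along each arc the sources and sinks alternate, beginning and ending with a source. If there are no sinks, each arc therefore has exactly one source. Conversely, given $\x$, orient each arc away from its point of $\x$. At every crossing not in $\x$, one edge of $\ab$ and one edge of $\bb$ point inward, and they are the sides of a unique corner. These corners form $s_{\x}$.
\end{proof}

The differential does not decrease the height of any region, so $\C(\Zc,s)$ is filtered by the region heights. For a function $D$ on the regions, let $\C_D$ be the corresponding graded piece. It is spanned by the height functions that restrict to $D$, and its differential flips only crossings.

\begin{theorem}\label{thm:split}
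Up to the signs of basis elements, we have
\[
\C_D\cong\bigotimes_{v}K_v(D),
\]
where each $K_v(D)$ is $0$, $\Z$, or $\Z\xrightarrow{\cong}\Z$. If $\C_D\neq0$, the factors of the third kind are those at the sinks of any state in $\C_D$. Thus $\C_D$ is either acyclic or spanned by a single state $s_{\x}$.
\end{theorem}

\begin{proof}
Once $D$ is fixed, each constraint of Lemma~\ref{lem:heights} involves only one crossing. At a crossing $v$, the height $h(v)$ must lie in four sets of two consecutive integers. Let $K_v(D)$ be spanned by the allowed values. Two values are allowed exactly when $v$ can be flipped, which means that it is a sink. The signs in Definition~\ref{def:complex} are those of a tensor product. The last statement follows from Lemma~\ref{lem:sinkfree}.
\end{proof}

The order on cells singles out a \emph{first sink} in every state that has one.

\begin{definition}\label{def:sweep}
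A \emph{sweep} from a generator $\x$ to a generator $\y$ is a sequence of states
\[
s_{\x}=u_0\longrightarrow l_1\longleftarrow u_1\longrightarrow l_2\longleftarrow\cdots\longleftarrow u_{r-1}\longrightarrow l_r=s_{\y},\qquad r\geq1,
\]
in which each rightward arrow flips a region, and each leftward arrow flips the first sink of $u_i$. Its sign is $(-1)^{r-1}$ times the product of the signs of these $2r-1$ flips. Define
\[
\dsw\x=\sum_{\y}\ \sum_{\text{sweeps from $\x$ to $\y$}}(\text{sign})\cdot\y .
\]
\end{definition}

\begin{corollary}\label{cor:reduced}
The map $\dsw$ is a differential on the free abelian group of generators of $\Zc$. Giving $\x$ the region heights of $s_{\x}$, this complex is filtered homotopy equivalent to $\C(\Zc)$.
\end{corollary}

\begin{proof}
Match each state whose first sink is upper with the result of flipping that sink. The unmatched states are the $s_{\x}$. Consider paths that alternate between unmatched flips, taken forward, and matched flips, taken backward. Suppose such a path reaches a state whose first sink is upper and then flips another crossing. The first sink remains upper, so the path can neither continue nor end at an unmatched state. Every forward step that matters therefore flips a region. It follows that there are no closed paths, and that the paths between unmatched states are the sweeps.

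Algebraic Morse theory \cite{Sko} now gives the differential $\dsw$ and a homotopy equivalence. The equivalence and its homotopies are sums over alternating paths, so they do not decrease any region height.
\end{proof}

\begin{example}
Take three horizontal and three vertical arcs in a disc. There are six generators and eight states; the two extra states have a sink at the central crossing. Four sweeps flip a single square. Four more pass through the sink, and each flips two adjacent squares. These eight sweeps correspond to the eight empty rectangles, so modulo $2$ we recover the differential that resolves crossings in a three-strand picture \cite{LOT}.
\end{example}

\section{The quasi-isomorphism for arc pairs}\label{sec:qi}

In this section we show that $\C(\Zc)$ is itself the Floer complex of a diagram equivalent to $\bar\Zc$. Choose a marked point in each inner region of $\Zc$, outside a small neighborhood of the arcs. All modifications below take place in this neighborhood and on the bands.

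\subsection{The checkerboard diagram}

We first cut each circle of $\bar\Zc$ into pieces, one for each of its crossings. Orient a circle $\bar a\in\bar\ab$, and let $e_1,\dots,e_k$ be the edges of its arc in order. Choose points $p_i\in e_i$, and points $p_k',\dots,p_1'$ in this order along the core of the band. Remove small discs around $p_i$ and $p_i'$, and join the two holes by a tube. We attach the tube so that it joins the left side of $\bar a$ to the left side, and the right side to the right side. The resulting surface is oriented.

Reconnect the curve by two lines along each tube. The part entering $p_i$ is joined to the part leaving $p_i'$, and the part entering $p_i'$ is joined to the part leaving $p_i$. This replaces $\bar a$ by circles $\alpha_v$, one through each crossing $v$ of the arc. Add the meridian of the $i$-th tube as a new circle $\beta_{e_i}$ in the \emph{opposite} family.

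Do this for every circle of $\bar\ab$. Do the same for $\bar\bb$, obtaining circles $\beta_v$ and meridians $\alpha_f$ for the edges $f$ of $\bb$. Call the result $\HD^+$.

If $v$ is an endpoint of $e$, then $\alpha_v$ meets $\beta_e$ once. Cancelling this pair removes the tube and rejoins the two circles that met $\beta_e$. Thus we recover $\bar\Zc$ from $\HD^+$ by cancelling the meridians one at a time. On the other hand, $\alpha_v$ and $\beta_v$ meet only at $v$, and the sets $\alpha_v\cup\beta_v$ are pairwise disjoint.

\begin{definition}
The \emph{checkerboard diagram} $\HD^\square$ is obtained from $\HD^+$ by cancelling the pairs $(\alpha_v,\beta_v)$ for all crossings $v$.
\end{definition}

\begin{lemma}\label{lem:checkerboard}
The circles of $\HD^\square$ are the meridians, one for each edge of $\Zc$. Moreover:
\begin{enumerate}
\item The crossings of $\HD^\square$ correspond to the corners of $\Zc$ whose sides are both edges. Hence the generators of $\HD^\square$ are the states of $\Zc$.
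\item The inner regions of $\HD^\square$ are a region $F^\square$ homeomorphic to $F$ for each inner region $F$, and a square $v^\square$ for each crossing $v$ adjacent to four edges.
\item At the crossing corresponding to $q$, two opposite quadrants lie in outer regions. The other two lie in $F_q^\square$ and $v_q^\square$, and have the type opposite to that of $q$. An outer region takes the place of $F_q^\square$ or $v_q^\square$ when it is not defined.
\end{enumerate}
\end{lemma}

\begin{proof}
First suppose that $v$ is adjacent to edges $e,e'$ of $\ab$ and $f,f'$ of $\bb$. Starting from $v$, the circle $\alpha_v$ meets $\beta_e$, runs along the band, meets $\beta_{e'}$, and returns to $v$. Its middle part has outer regions on both sides. The same description applies to $\beta_v$.

The square $Q$ glued in at $v$ is therefore divided into a $3\times3$ board, by segments of $\beta_e,\beta_{e'}$ in one direction and $\alpha_f,\alpha_{f'}$ in the other. The four vertices of $Q$ correspond to the four corners at $v$. The tile at the vertex for $q$ is attached to $F_q$, and its inner vertex is the intersection of the meridians of the two sides of $q$. The four tiles at the middles of the sides of $Q$ are attached to outer regions. The central tile is a new region $v^\square$.

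If an end replaces one of the four edges, the corresponding segment is absent. The tiles it would have separated merge, and each merged tile is attached to an outer region. In particular, there is no central inner tile.

An inner region $F$ gains a half-tube along each side and a tile at each corner, which does not change its topology. Along its boundary, each edge of $\ab$ has been replaced by part of a $\beta$-circle, and each edge of $\bb$ by part of an $\alpha$-circle. Thus the type of each corner is reversed. The central tile is diagonally opposite to the corner tile, so its corner has the same type.
\end{proof}

\subsection{Holomorphic curves in the checkerboard diagram}

By Lemma~\ref{lem:checkerboard} and \eqref{eq:domain}, a function $D$ on the inner regions of $\HD^\square$ is a domain from $s$ to $t$ exactly when
\begin{equation}\label{eq:checkerdomain}
\one_t(q)-\one_s(q)=\varepsilon(q)\bigl(D(F_q^\square)+D(v_q^\square)\bigr)
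\end{equation}
for all $q$. Comparing with \eqref{eq:height}, domains correspond to height functions through $h(F)=D(F^\square)$ and $h(v)=-D(v^\square)$.

\begin{proposition}\label{prop:checkerFloer}
For a suitable almost complex structure, $\SFC(\HD^\square)$ is isomorphic to $\C(\Zc)$ by a map that sends each state to itself, up to sign. The relative Maslov grading is $\gr$.
\end{proposition}

\begin{proof}
If the right side of \eqref{eq:checkerdomain} is nonzero, then $q$ lies in exactly one of $s$ and $t$. Hence
\[
n_s(D)+n_t(D)=\tfrac14\sum_q\bigl(D(F_q^\square)+D(v_q^\square)\bigr).
\]
This cancels the contribution of the corners to the Euler measure in \eqref{eq:index}. We get $\mu(D)=\sum_R\chi(R)D(R)$, summed over the inner regions $R$ of $\HD^\square$, which proves the statement about gradings.

Now let $D$ be positive. By \eqref{eq:checkerdomain}, every region in $D$ has multiplicity one, and no two corners of such regions lie at the same crossing. Moreover, every side of such a region has one endpoint in $s$. Each circle contains only one point of $s$, so all these sides lie on different circles. Thus $D$ is a union of embedded regions $R_1,\dots,R_k$ with convex corners and disjoint closures, and the remaining points of $s$ lie outside $D$. Each $R_i$ is by itself a domain starting at $s$, of index $\chi(R_i)$.

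Choose an almost complex structure that is split outside one small disc in each inner region, and generic over these discs. This achieves transversality as in \cite[Section 3]{Lip}, since every nontrivial component of a curve passes over one of the discs with degree one. By the open mapping theorem, a curve representing $D$ has one nontrivial component over each $R_i$. Adding trivial strips to this component gives a curve representing $R_i$, so $\chi(R_i)\geq1$. If $\mu(D)=1$, it follows that $D$ is a single disc region. Such a domain contributes $\pm1$.

The Floer differential is therefore the sum of all flips, with some signs. Two opposite vertices of a square are joined by a unique domain, and this domain has exactly two decompositions into flips. The relation $\de^2=0$ thus forces every square to anticommute. Lemma~\ref{lem:signs} completes the proof.
\end{proof}

\subsection{Comparison with the closure}

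\begin{theorem}\label{thm:arcs}
The complex $\C(\Zc)$ is homotopy equivalent to $\SFC(\bar\Zc)$. More precisely:
\begin{enumerate}
\item There is a height function from $s_{\x}$ to $s_{\y}$ with region heights $D$ if and only if $D$ is a domain from $\x$ to $\y$ in $\bar\Zc$.
\item There is a grading-preserving isomorphism $\Psi$ from the complex of Corollary~\ref{cor:reduced} to $\SFC(\bar\Zc)$, such that $\Psi(\x)$ is $\pm\x$ plus a combination of generators reached from $\x$ by nonzero positive domains.
\end{enumerate}
\end{theorem}

\begin{proof}
Given $\x$, define a generator $\x^+$ of $\HD^+$ as follows. Take the points of $\x$. For each edge, add the point where its meridian meets the circle through $v$, where $v$ is the crossing toward which the edge points in $s_{\x}$. Cancelling the meridians takes $\x^+$ to $\x$, and cancelling the pairs $(\alpha_v,\beta_v)$ takes $\x^+$ to $s_{\x}$. By Lemma~\ref{lem:cancel},
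\begin{equation}\label{eq:epsilon}
\epsilon(s_{\x},s_{\y})=\epsilon(\x,\y).
\end{equation}
Since height functions are domains in $\HD^\square$, this proves (1).

Combining Corollary~\ref{cor:reduced}, Proposition~\ref{prop:checkerFloer}, Lemma~\ref{lem:cancel}, and Theorem~\ref{thm:invariance}, we obtain a filtered homotopy equivalence $\Psi$ between the two complexes in (2). Every inner region of $\Zc$ is marked. Hence, in each complex, distinct generators have distinct degrees, and the associated graded differential is zero. It follows that $\Psi$ is an isomorphism on associated graded groups, and so is an isomorphism.

It remains to check that $\Psi$ matches each generator with itself. By \eqref{eq:epsilon}, there is a fixed $\tau\in A$ such that $s_{\x}$ has degree $\sigma(\x)+\tau$ for all $\x$. The associated graded groups are isomorphic, so translation by $\tau$ preserves the finite nonempty set $\{\sigma(\x)\}$. Each circle of $\bar\Zc$ runs once over its own band, so $A\cong H_1(\Sigma\setminus\z)$ is torsion-free. Therefore $\tau=0$.
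\end{proof}

\section{Unrolling circular backbones}\label{sec:unroll}

\subsection{The example of interest}

Let $\HD=(\Sigma,\als,\bes)$ be any diagram, with a generator $\x_0$. Choose disjoint properly embedded arcs $\lambda_1,\dots,\lambda_g$ such that $\lambda_i$ crosses $\alpha_i$ once and misses the other $\alpha$-circles. They exist because every component of $\Sigma\setminus\als$ meets $\de\Sigma$. Choose arcs $\kappa_j$ for $\bes$ in the same way, with everything in general position.

Choose thin annuli $A_i\supset\alpha_i$ and $B_j\supset\beta_j$. Give $A_i$ oriented coordinates $(\R/\Z)\times[-1,1]$ in which $\alpha_i$ is the core and $\lambda_i\cap A_i=\{0\}\times[-1,1]$. We may assume that the circles $\beta_j$ and the arcs $\kappa_j$ meet $A_i$ in vertical segments. Treat the $B_j$ likewise.

\begin{definition}\label{def:unrolled}
Let $a_i$ be obtained from $\lambda_i$ by replacing $\lambda_i\cap A_i$ with the spiral
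\[
\{(t,t/n): -n\leq t\leq n\}.
\]
Define $b_j$ from $\kappa_j$ in the same way. The \emph{unrolled pair} is $\Zc_n=(\Sigma,\ab,\bb)$.

Near a crossing of $\alpha_i$ and $\beta_j$, the two spirals form a square grid. Let $\x_0''$ be the generator of $\Zc_n$ that lies near $\x_0$ and uses the turn $0<t<1$ of every spiral. We set
\[
\C(\HD,\x_0,n)=\C(\Zc_n,s_{\x_0''}).
\]
\end{definition}

Visually, the position of a point on $a_i$ records a point of $\alpha_i$ together with the number of times it has wound around.

We compare three diagrams on the surface $\bar\Sigma$ of the closure:
\[
\HD_0=(\bar\Sigma,\als,\bes),\qquad \HD_1=(\bar\Sigma,\bar\ab,\bes),\qquad \HD_2=(\bar\Sigma,\bar\ab,\bar\bb)=\bar\Zc_n .
\]
The first has the same Floer complex as $\HD$. Their base generators are $\x_0$, $\x_0'$, and $\x_0''$, where $\x_0'$ lies near $\x_0$ and uses the turn $0<t<1$ of each $a_i$. From now on, $\z$ consists of one point in each component of the complement in $\Sigma$ of all the annuli and all the arcs $\lambda_i,\kappa_j$. We define $\Pc_m(\HD_r)$ and $\CF_m(\HD_r)$ using this set.

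\subsection{Lifting domains}

\begin{lemma}\label{lem:lift}
Let $n\geq2m+2$. Collapsing the annuli to their cores gives bijections
\[
\Pc_m(\HD_2)\to\Pc_m(\HD_1)\to\Pc_m(\HD_0)
\]
that preserve the multiplicities at $\z$. In particular, an element of any of these sets is determined by its multiplicities at $\z$.
\end{lemma}

\begin{proof}
We compare $\HD_2$ with $\HD_0$; for $\HD_1$, omit the steps involving the $b_j$. Let $D''\in\Pc_m(\HD_2)$. Its boundary does not run over a band, so it meets $a_i$ in a single segment starting at the point of $\x_0''$.

Take a vertical segment across $A_i$ that misses the annuli $B_j$ and the arcs $\lambda_i,\kappa_j$. The multiplicities of $D''$ at its two ends differ by at most $2m$, and it crosses all turns of the spiral with the same sign. Thus $\de D''\cap a_i$ crosses it at most $2m$ times, and makes fewer than $2m+1$ turns. It therefore stays in the spiral part of $a_i$. The same holds on each $b_j$. Collapsing the annuli now turns $D''$ into a domain of $\HD_0$ with the same multiplicities at $\z$.

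Conversely, let $D\in\Pc_m(\HD_0)$. The part of $\de D$ on $\alpha_i$ is a path from the point of $\x_0$ that makes at most $2m$ turns. It lifts uniquely to a path in the spiral starting at the point of $\x_0''$. The paths on the $\beta_j$ lift in the same way. Near each endpoint of $D$, the two lifted paths select one strand of each spiral, and hence one crossing of the grid. The resulting cycle is homologous to $\de D$ inside the union of the annuli. It therefore bounds a domain $D''$ with the same multiplicities at $\z$.

The two constructions are mutually inverse, because a domain is determined by its boundary.
\end{proof}

We write $D'$ and $D''$ for the lifts of $D\in\Pc_m(\HD_0)$. By a \emph{sweep from $D$ to $E$} we mean a sweep in $\Zc_n$ from the endpoint of $D''$ to the endpoint of $E''$. This defines the map $\dsw$ of Theorem~\ref{thm:IntroChain}. A \emph{sweep of} a positive domain $D$ is a sweep from $0$ to $D$, where $\x_0$ is the initial generator of $D$ and $m$ is at least its largest multiplicity.

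\subsection{Triangle maps}

\begin{proposition}\label{prop:triangle}
Let $n\geq2m+2$, and identify the three bases by Lemma~\ref{lem:lift}. There are grading-preserving isomorphisms of complexes
\[
\CF_m(\HD_2)\cong\CF_m(\HD_1)\cong\CF_m(\HD_0),
\]
each of which sends $D$ to $\pm D$ plus a combination of elements $E>D$.
\end{proposition}

\begin{proof}
We begin with the second isomorphism. The circles $\als$ and $\bar\ab$ have a single generator $\Theta$, consisting of the points $t=0$ of the spirals. They bound no nonzero periodic domain.

Each $D\in\Pc_m(\HD_0)$ determines a \emph{small triangle} $\psi_D$ in the triple diagram $(\als,\bar\ab,\bes)$. If $D'$ ends at the point of $a_i$ with parameter $t$, then the part of $\psi_D$ in $A_i$ is the image of the Euclidean triangle with vertices
\[
(0,0),\qquad(t,0),\qquad(t,t/n)
\]
in the universal cover of $A_i$. For either sign of $t$, its boundary passes counterclockwise along $\als$, $\bes$, and $\bar\ab$ in that order. Thus $\psi_D$ has inputs $\Theta$ and the endpoint of $D'$, and its output is the endpoint of $D$. It has multiplicity zero at $\z$. Comparing boundaries gives
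\begin{equation}\label{eq:smalltriangle}
\psi_0+D=D'+\psi_D .
\end{equation}

Define
\[
f(D')=\sum_{E\in\Pc_m(\HD_0)}\#\M(\psi_0+E-D')\,E,
\]
where only classes of index zero are counted, and the moduli spaces are oriented compatibly with gluing as in \cite[Section 8]{OS04a}. By positivity at $\z$, the coefficient of $E$ vanishes unless $E\geq D$.

Consider the ends of the moduli space of a class $\psi_0+E-D'$ of index one. No strip breaks off at $\Theta$, since $\als$ and $\bar\ab$ bound no nonzero domain. A strip breaking off at either of the other vertices gives an intermediate domain whose multiplicities at $\z$ lie between those of $D$ and $E$. That domain again belongs to $\Pc_m$. Hence $f$ is a chain map, and it preserves relative gradings by additivity of the index.

By \eqref{eq:smalltriangle}, the coefficient of $D$ in $f(D')$ is $\#\M(\psi_D)$. No strip can break off from this class. Indeed, its domain would have multiplicity zero at $\z$, and so would vanish by Lemma~\ref{lem:lift}. The count is thus independent of the almost complex structure, and we compute it with a split one. A representative has one component over each annulus $A_i$. This component has degree one over the model triangle, because $\alpha_i$ is the only $\alpha$-circle in $A_i$. It is therefore a disc, and it lifts to the universal cover of $A_i$. By the Riemann mapping theorem there is exactly one such disc, and it is regular of index zero. So $\#\M(\psi_D)=\pm1$, and $f$ is an isomorphism of the required form.

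The first isomorphism is constructed in the same way from the triple diagram of $\bar\ab$, $\bes$, and $\bar\bb$, with small triangles in the annuli $B_j$. The handedness of the spirals determines the direction of this triangle map. The direction does not matter, since the inverse of a map of the required form has the same form.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:IntroChain}]
Apply Theorem~\ref{thm:arcs} to $\Zc_n$. Consider the set of endpoints of the domains $D''$, for $D\in\Pc_m$. It contains every generator that lies between two of its elements in the order given by positive domains. Both differentials, the map $\Psi$, and its inverse respect this order. They therefore induce maps on the subquotient spanned by this set. Thus $\dsw$ is a differential on $\CF_m$, and $\Psi$ induces an isomorphism from $(\CF_m,\dsw)$ to $\CF_m(\HD_2)$.

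If $E''-D''$ is nonzero and positive, then $E>D$ by Lemma~\ref{lem:lift}. So this isomorphism is triangular. Composing it with the isomorphisms of Proposition~\ref{prop:triangle} gives $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:IntroHomology}]
Since $H_2(M)=0$, we can choose $m$ so that $\Pc_m(\HD_0)$ contains every domain starting at $\x_0$. We claim that, for large $n$, the set $\Pc_m(\HD_2)$ contains every domain starting at $\x_0''$.

Let $G$ be such a domain. Collapsing the annuli turns $\de G$ into a null-homologous cycle
\[
\sum_ik_i\alpha_i+\sum_jl_j\beta_j+c .
\]
Here $|k_i|$ and $|l_j|$ are within one of the numbers of turns that $\de G$ makes along $a_i$ and $b_j$. The cycle $c$ has coefficients $0$ and $\pm1$ in the graph formed by the circles and the arcs $\lambda_i,\kappa_j$. There are finitely many possibilities for $c$, independent of $n$. The classes of the $\alpha_i$ and $\beta_j$ are linearly independent, because $H_2(M)=0$. Hence the $k_i$ and $l_j$ are bounded independently of $n$. For large $n$, the cycle $\de G$ therefore stays in the spirals, and $G$ collapses to a domain of $\HD_0$. This proves the claim.

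Thus $\CF_m(\HD_2)$ is the entire summand of $\SFC(\bar\Zc_n)$ containing $\x_0''$. By Corollary~\ref{cor:reduced} and Theorem~\ref{thm:arcs}, this summand is homotopy equivalent to $\C(\HD,\x_0,n)$. By Proposition~\ref{prop:triangle}, it is isomorphic to $\CF_m(\HD_0)$, whose homology is $\SFH(M,\gamma,\mathfrak s;\Z)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:IntroCount}]
Let $\x_0$ be the initial generator of $D$, and take $m$ with $D\in\Pc_m$. No element of $\Pc_m$ lies strictly between $0$ and $D$. The coefficient of $D$ in $\Phi(\dsw0)$ is therefore the signed number of sweeps of $D$, up to sign. The coefficient of $D$ in $\de\Phi(0)$ is $\pm\#\Mh(D)$. These coefficients are equal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:IntroKauffman}]
Take the doubly pointed diagram of \cite{OS03}, whose generators are the Kauffman states, and delete a disc around the basepoint $w$. The result is a diagram for a ball, so for large $m$ the complex $\CF_m$ is all of $\widehat{\CF}(S^3;\Z)$. The Alexander filtration is measured by multiplicity at the other basepoint. The map $\Phi$ and its inverse do not decrease any multiplicity, so both are filtered.
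\end{proof}

\begin{remark}\label{rem:nice}
Suppose that $\HD$ is nice, so that every inner region is a bigon or a rectangle. By \eqref{eq:index}, every nonzero positive domain then has positive index. Since $\Phi$ preserves gradings, it is diagonal. Thus the sweep counts give the analytic signs of all the empty bigons and rectangles in $\CF_m$ simultaneously, up to the signs of basis elements.
\end{remark}

\end{document}
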